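\documentclass{amsart}
\usepackage{amsthm,amssymb}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
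\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\begin{document}

\title{Frobenius amplitude of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\LL$ be an ample invertible sheaf on a smooth projective variety of dimension $n$ in characteristic $0$. We show that $\mm_x\otimes\LL^{n+1}$ is Frobenius ample for every point $x$ outside a closed subset of codimension $2$. Neither the exponent nor the codimension can be improved. It follows that the Ein--K\"uchle--Lazarsfeld bound for Seshadri constants holds in codimension $1$, and that $\omega_X\otimes\LL^m$ separates $s$-jets in codimension $1$ once $m>n(s+1)$. We also obtain an effective criterion for twisted ideal sheaves of points to form an ample sequence.
\end{abstract}

\maketitle

\section{Introduction}

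In this paper $X$ is a smooth projective variety of dimension $n\geq1$ over an algebraically closed field $k$ of characteristic $0$, and $\LL$ is an ample invertible sheaf on $X$. Points are closed, and $\mm_x$ is the ideal sheaf of $x$.

Serre's theorem says that $\mm_x\otimes\LL^m$ acquires any desired vanishing once $m$ is large, but it does not say how large. Fujita's conjectures predict that for adjoint sheaves the answer depends only on $n$. We study the same problem for the following, much stronger, kind of vanishing, which was introduced by Arapura \cite{Ara}.

\begin{definition}[{\cite[Definition~1.2]{Ke}}]\label{def:F-ample}
In characteristic $p>0$, a coherent sheaf $\G$ is \emph{$F$-ample} if, for each locally free coherent $\calE$,
\[
H^i(\calE\otimes F^{e*}\G)=0,\quad i>0,\ e\gg0,
\]
where $F$ is the absolute Frobenius morphism. In characteristic $0$, one asks that this hold on all closed fibers of some \emph{arithmetic thickening}, that is, of some model over a finitely generated subring of $k$.
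\end{definition}

Keeler proved that this one notion controls Serre vanishing for arbitrary sequences of sheaves \cite[Theorem~1.3]{Ke}. The basic way to verify it is through Castelnuovo--Mumford regularity \cite{Ara,Ke}. That requires a globally generated polarization, and so gives no bound in terms of $n$ when $\LL$ is merely ample. Our main theorem supplies such a bound.

\begin{theorem}\label{thm:main}
For each real number $t>n$ there is a closed subset $Z_t\subset X$ of codimension at least $2$ with the following property. Let $x_1,\dots,x_\ell\in X\setminus Z_t$, where $\ell\geq1$ and repetitions are allowed. Let $\calI$ be an ideal sheaf containing $\mm_{x_1}\cdots\mm_{x_\ell}$, and let $\calM$ be a globally generated invertible sheaf. Then
\[
\calI\otimes\LL^m\otimes\calM \text{ is $F$-ample for all } m\geq t\ell.
\]
In particular, $\mm_x\otimes\LL^{n+1}$ is $F$-ample for all $x\notin Z_{n+1}$.
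\end{theorem}

The last statement is optimal in two ways. On $\PP^n$ the sheaf $\mm_x(n)$ is never $F$-ample, and no exponent depending only on $n$ will work in codimension $2$ (Remark~\ref{rem:optimal}). In the language of Musta\c t\u a and Schwede \cite{MS}, we show that the Frobenius--Seshadri constant of $\LL$ at $x\notin Z_t$ is at least $1/t$ on every closed fiber of a thickening.

The closest earlier result is that of Ein, K\"uchle and Lazarsfeld \cite{EKL}. They proved that the Seshadri constant satisfies $\eps(\LL,x)\geq1/n$ at a very general point, and conjectured that $\eps(\LL,x)\geq1$ there. Passing from Seshadri constants to Frobenius--Seshadri constants loses a factor of $n$ \cite{MS}. So their theorem, even with Nakamaye's improvement \cite{Nak}, leads to an exponent of order $n^2$. The exponent $n+1$ is what their conjecture would give. Our theorem also covers the general point of \emph{every} divisor on $X$, and this has consequences which do not mention the Frobenius morphism.

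\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item We have $\eps(\LL,x)\geq1/t$ for $x\notin Z_t$. Hence $\eps(\LL,x)\geq1/n$ outside a countable union of subvarieties of codimension at least $2$.
\item For each $\ell\geq1$ there is a closed subset $Z\subset X$ of codimension at least $2$ such that, for $m>n\ell$, the sheaf $\omega_X\otimes\LL^m$ separates $(\ell-1)$-jets at each point of $X\setminus Z$, and separates each subscheme of $X\setminus Z$ of length $\ell$.
\end{enumerate}
\end{corollary}

For surfaces, (1) follows from a stronger theorem of Ein and Lazarsfeld \cite{EL}. Part (2) should be compared with \cite{EKL}, where $s$-jets are separated at a general point for $m>n(n+s)$. Fujita's freeness conjecture was recently proved in \cite{O}, after a linear bound in \cite{Han}. We do not prove his very ampleness conjecture, since we say nothing about the points of $Z$.

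Section~\ref{S:counting} collects some elementary estimates. In Section~\ref{S:centers} we make a given point a log canonical center, in the presence of an arbitrary klt boundary, using a divisor of degree barely more than $n$. We have no reference for this form of the statement, so we prove it in full, but we do not claim the method. It minimizes a finite-dimensional version of the $H$-invariant of K-stability theory \cite{HL}, and to our knowledge a minimization of this kind also underlies \cite{O}. The use of bases adapted to two filtrations comes from \cite{AZ}.

The new step is in Section~\ref{S:frobenius}. Modulo $p$, a log canonical center gives a section lying close to the socle of $\OO_X/\mm_x^{[q]}$. We move $x$ along a divisor $S$ and differentiate with respect to $x$, in the spirit of \cite{EKL}. The direction normal to $S$, in which $x$ cannot move, is handled by varying the coefficient of $S$ in the boundary. Section~\ref{S:F-ample} completes the proofs and gives the application to ample sequences.

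\section{Hilbert functions and lattice points}\label{S:counting}

Fix $r\geq1$ such that $\LL^r$ is very ample, and let $R=\bigoplus_{i\geq0}H^0(X,\LL^{ri})$. This is a finite module over a polynomial subring $P$ on $n+1$ elements of degree $1$. Say it is generated in degrees at most $a$. The point of the first two lemmas is that they are uniform in the ideal and in the subvariety.

\begin{lemma}\label{lem:growth}
Let $I\subseteq R$ be a homogeneous ideal. If $a<i\leq m$, then
\[
\dim (R/I)_i\geq\Bigl(\frac{i-a}{m}\Bigr)^n\dim(R/I)_m.
\]
\end{lemma}
\begin{proof}
Write $R/I$ as a quotient of a free $P$-module and pass to an initial submodule. Then $R/I$ has the Hilbert function of a direct sum of modules $(P/J)(-b)$, with $J$ a monomial ideal and $0\leq b\leq a$.

Choose a monomial of degree $j+1$ uniformly at random, and delete one of its $j+1$ factors at random. The result is uniformly distributed in degree $j$. A divisor of a monomial outside $J$ lies outside $J$. Thus $\dim(P/J)_j/\dim P_j$ does not increase with $j$. Finally,
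\[
\frac{\dim P_{i-b}}{\dim P_{m-b}}=\prod_{s=1}^n\frac{i-b+s}{m-b+s}\geq\Bigl(\frac{i-a}{m}\Bigr)^n.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:subvariety}
Let $W\subseteq X$ be a subvariety of dimension $d\geq1$. For $j\geq r^n$, the image of $R_j$ in $H^0(W,\LL^{rj}|_W)$ has dimension at least $r^d(j-r^n)^d/d!$.
\end{lemma}
\begin{proof}
A general choice of $d+1$ elements of $R_1$ defines a finite map $W\to\PP^d$ of degree $r^d(\LL^d\cdot W)\geq r^d$. One more general element $s\in R_1$ gives a primitive element for the extension of function fields. So the products of $s^i$, for $0\leq i<r^d$, with the monomials of degree $j-i$ on $\PP^d$ are linearly independent on $W$.
\end{proof}

We write $|\gamma|$ for the sum of the coordinates of $\gamma\in\NN^d$.

\begin{lemma}\label{lem:lattice}
Let $\Gamma,\Gamma'\subset\NN^d$ be finite and nonempty. Then
\begin{enumerate}
\item $\#(\Gamma+\Gamma'+\{0,1\}^d)^{1/d}\geq(\#\Gamma)^{1/d}+(\#\Gamma')^{1/d}$;
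\item $\sum_{\gamma\in\Gamma}|\gamma|\geq\frac{d}{d+1}(d!)^{1/d}(\#\Gamma)^{1+1/d}-\frac d2\#\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply the Brunn--Minkowski inequality to $\Gamma+[0,1]^d$ and $\Gamma'+[0,1]^d$. For (2), integrate the sum of the coordinates over $\Gamma+[0,1]^d$. Among subsets of $\RR_{\geq0}^d$ of volume $\#\Gamma$, this integral is least for the standard simplex with side $(d!\,\#\Gamma)^{1/d}$.
\end{proof}

\section{Log canonical centers of small degree}\label{S:centers}

Let $B$ be an effective $\QQ$-divisor, and let $X^\circ$ be the open set on which $(X,B)$ is klt. Our goal in this section is the following. Note that the degree of $B$ plays no role.

\begin{theorem}\label{thm:center}
Let $x\in X^\circ$, $t>n$ and $\eps>0$. Then there are a nonzero $f\in H^0(X,\LL^\mu)$, for some $\mu>0$, and a rational number $c>0$ with $c\mu<t$, such that
\begin{enumerate}
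\item $(X,B+c\divi f)$ is klt at $x$;
\item some prime divisor over $X$ with center $\{x\}$ has log discrepancy less than $\eps$ for this pair.
\end{enumerate}
\end{theorem}

All valuations will be quasi-monomial, and we allow the trivial one. We write $A(v)$ for the log discrepancy of $v$ with respect to $(X,B)$. The following facts are standard; see \cite{JM} and \cite[Chapter~9]{PAG}. Suppose $(X,B+D)$ is log canonical (lc) at $y$. Then $A(v)\geq v(D)$ for every $v$ whose center contains $y$. If equality holds, we call $v$ an \emph{lc place through $y$}. On a log resolution, the lc places through $y$ are the monomial valuations at those strata of the divisors with $A(E)=\ord_ED$ whose image contains $y$.

We also use the summation formula for multiplier ideals \cite[Corollary~2]{JoM}. For an effective $\QQ$-divisor $\Delta$ and nonzero ideals $\fa_i$, it states that
\begin{equation}\label{eq:summation}
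\calJ\bigl(X,\Delta;(\textstyle\sum_i\fa_i)^\gamma\bigr)=\sum_{\lambda_i\geq0,\ \sum\lambda_i=\gamma}\calJ\bigl(X,\Delta;\prod_i\fa_i^{\lambda_i}\bigr).
\end{equation}

\begin{lemma}\label{lem:convex}
Let $y\in X^\circ$, let $D_1,\dots,D_N$ be effective divisors, and let $c_i>0$ be real numbers such that $(X,B+\sum c_iD_i)$ is lc at $y$. Then the vectors $(v(D_1),\dots,v(D_N))$, for $v$ an lc place through $y$, form a convex cone $\Lambda$.
\end{lemma}
\begin{proof}
The conditions for being lc, and for having given lc places, are rational linear conditions on the $c_i$. So we may assume that the $c_i$ are rational. The set $\Lambda$ is a finite union of rational polyhedral cones, and hence is closed. It is therefore enough to show that $\Lambda$ contains each integral point $b\neq0$ in the relative interior of its convex hull. Let $I=\{i\colon b_i>0\}$. The coordinates outside $I$ vanish on all of $\Lambda$.

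Let $M$ be a common multiple of the $b_i$, $i\in I$, and set
\[
\fa=\sum_{i\in I}\OO_X\Bigl(-\frac{M}{b_i}D_i\Bigr),\qquad\gamma=\frac1M\sum_{i\in I}c_ib_i,\qquad\Delta=B+\sum_{i\notin I}c_iD_i.
\]
For any valuation $v$ we have
\begin{equation}\label{eq:min}
\gamma\,v(\fa)\leq\sum_{i\in I}c_iv(D_i),
\end{equation}
with equality only if $v(D_i)/b_i$ is the same for all $i\in I$.

Suppose $(X,\Delta;\fa^\gamma)$ were klt at $y$. By \eqref{eq:summation}, some pair $(X,\Delta+\sum_{i\in I}\lambda_i(M/b_i)D_i)$ with $\sum\lambda_i=\gamma$ would be klt at $y$. Write $b_i=\sum_E\nu_E\ord_ED_i$, where $\nu_E>0$ and the $E$ are divisorial lc places through $y$ of the original pair. The log discrepancies of the $E$ for the new pair, summed with weights $\nu_E$, give $\sum_{i\in I}c_ib_i-M\gamma=0$. This is impossible for a klt pair.

So some divisor $E$, whose center contains $y$, has log discrepancy at most $0$ for $(X,\Delta;\fa^\gamma)$. By \eqref{eq:min}, $E$ is an lc place of the original pair and equality holds there. Thus $(\ord_ED_i)_i$ is a multiple of $b$. It is not zero, since $(X,B)$ is klt at $y$.
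\end{proof}

For now, fix an integer $m>a$ and a rational number $\tau>0$, and let $N=\dim R_m$. The \emph{entropy} of a probability vector $p=(p_1,\dots,p_N)$ is $h(p)=-\sum p_i\log p_i$. Gibbs' inequality says that $h(p')\leq-\sum p'_i\log p_i$, with equality only for $p'=p$.

\begin{definition}
For $y\in X^\circ$ and a basis $\mathbf s=(s_i)$ of $R_m$, let $P(y,\mathbf s)$ be the rational polytope of probability vectors $p$ such that $(X,B+\tau\sum p_i\divi s_i)$ is lc at $y$. Set
\[
h(y)=\min_{\mathbf s}\ \max_{p\in P(y,\mathbf s)}h(p).
\]
\end{definition}

The variety of bases has a finite stratification over whose strata there are simultaneous log resolutions. Hence only finitely many polytopes occur as $y$ and $\mathbf s$ vary. So the minimum exists, and $h(y)$ takes finitely many values.

Let $v$ be a valuation whose center contains $y$, and let $p\in P(y,\mathbf s)$. Gibbs' inequality gives
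\begin{equation}\label{eq:gibbs}
h(p)\leq\tau\sum p_iv(s_i)+\log\sum e^{-\tau v(s_i)}\leq A(v)+\log\sum e^{-\tau v(s_i)}.
\end{equation}
Thus the right side is an upper bound for $h(y)$, for any basis.

\begin{lemma}\label{lem:maximizer}
Let $p$ maximize the entropy on $P(y,\mathbf s)$. Then there is a valuation $v$, whose center contains $y$, such that $p_i$ is proportional to $e^{-\tau v(s_i)}$ and equality holds throughout \eqref{eq:gibbs}.
\end{lemma}
\begin{proof}
Some $s_i$ does not vanish at $y$, and $(X,B)$ is klt at $y$. So the polytope contains a vector with positive entries, and it follows that all $p_i>0$. By the Lagrange conditions,
\[
-\log p_i=\tau\sum_E\nu_E\ord_Es_i+\text{constant},
\]
where $\nu_E\geq0$ and the $E$ are lc places through $y$ of $(X,B+\tau\sum p_i\divi s_i)$. Lemma~\ref{lem:convex} lets us replace $\sum\nu_E\ord_E$ with a single lc place $v$.
\end{proof}

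\begin{lemma}\label{lem:semicontinuity}
For every real $c$, the set $\{y\in X^\circ\colon h(y)\leq c\}$ is closed in $X^\circ$.
\end{lemma}
\begin{proof}
Say that a basis $\mathbf s$ \emph{belongs} to the complete flag formed by the subspaces $\langle s_i,\dots,s_N\rangle$ of $R_m$. Let $p_1\geq\dots\geq p_N>0$ be a probability vector. Consider the pairs consisting of a point $y\in X^\circ$ and a flag such that
\[
-\sum p_i'\log p_i\leq h(p)
\]
for every basis $\mathbf s'$ belonging to the flag and every rational $p'\in P(y,\mathbf s')$. Being lc is an open condition in families \cite[Section~9.5.D]{PAG}, and the map from bases to flags is open. So these pairs form a closed set. The flag variety is proper, so the image $C_p\subseteq X^\circ$ of this set is closed. By Gibbs' inequality, $h(y)\leq h(p)$ on $C_p$.

Now let $\mathbf s$ and $p$ realize $h(y)$, ordered so that $p$ is decreasing, and take $v$ as in Lemma~\ref{lem:maximizer}. Any $\mathbf s'$ belonging to the same flag has $v(s_i')\geq v(s_i)$. For $p'\in P(y,\mathbf s')$ we get
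\[
-\sum p'_i\log p_i=\tau\sum p_i'v(s_i)+\log\sum e^{-\tau v(s_i)}\leq A(v)+\log\sum e^{-\tau v(s_i)}=h(p).
\]
So $y\in C_p$. Only finitely many $p$ arise in this way, and hence our set is a finite union of sets $C_p$.
\end{proof}

For a valuation $v$, the sections with $v(s)>\lambda$ span a homogeneous ideal $I_\lambda\subseteq R$. A basis of $R_i$ is \emph{adapted} to $v$ if each $(I_\lambda)_i$ is spanned by part of it. Set
\[
Q_i(v)=\int_0^\infty\tau e^{-\tau\lambda}\dim(R/I_\lambda)_i\,d\lambda.
\]
Then $Q_i(v)\leq\sum e^{-\tau v(s)}$, the sum being over any basis of $R_i$, with equality for an adapted basis. Lemma~\ref{lem:growth} gives, for $j\geq1$,
\begin{equation}\label{eq:sum}
\sum_{l\geq1}Q_{m-lj}(v)\geq\sigma(m,j)\,Q_m(v),\qquad\sigma(m,j)=\sum_{l\geq1,\ m-lj>a}\Bigl(\frac{m-lj-a}{m}\Bigr)^n.
\end{equation}
Here $\sigma(m,j)$ does not depend on $v$, and $\sigma(m,j)/m\to1/(j(n+1))$ as $m\to\infty$.

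\begin{proof}[Proof of Theorem~\ref{thm:center}]
Choose a rational $\theta$ with $n+1<\theta<t(n+1)/n$. Choose $j$ so large that $j'=j-n-r^n$ satisfies $\theta j'>(n+1)j$. Then choose $m$ so large that, with $\tau=\theta/(rm)$,
\begin{equation}\label{eq:choice}
\tau\bigl(rj'\sigma(m,j)-\tfrac12\bigr)>1\qquad\text{and}\qquad\theta\bigl(1-\sigma(m,1)/m\bigr)<t.
\end{equation}
Apply Lemma~\ref{lem:maximizer} to a basis realizing $h(x)$. We get $v$ with $h(x)\geq A(v)+\log Q_m(v)$. Applying \eqref{eq:gibbs} to an adapted basis, we see that
\begin{equation}\label{eq:hx}
h(x)=A(v)+\log Q_m(v).
\end{equation}
Let $W\ni x$ be the center of $v$, and let $d=\dim W$. We claim that $d=0$.

Suppose that $d\geq1$. The valuation $v$ is monomial, with positive weights, along a stratum $T$ of a log resolution, and $T$ dominates $W$. (If $v$ is trivial, then $T$ is the whole resolution.) Let $z\in T$ be a general point, with image $y\in W\cap X^\circ$. By generic smoothness, there are local coordinates at $z$ such that the first $n-\dim T$ define the divisors through $T$, and the last $d$ are functions on $X$ which restrict to coordinates of $W$ at $y$.

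Write the exponent of a monomial as $(u,\gamma)\in\NN^{n-d}\times\NN^d$. Its $v$-weight depends only on $u$; call it $v(u)$. Order the exponents by $v(u)$, then by $|\gamma|$, then lexicographically. Trivialize $\LL$ near $y$. Let $\Gamma_i$ be the set of least exponents of the Taylor series at $z$ of the nonzero elements of $R_i$. Set
\[
\Gamma_i(u)=\{\gamma\colon(u,\gamma)\in\Gamma_i\},\qquad N_i(u)=\#\Gamma_i(u).
\]
We have $\Gamma_i+\Gamma_{i'}\subseteq\Gamma_{i+i'}$. A basis with distinct least exponents is adapted to $v$, so $Q_i(v)=\sum_ue^{-\tau v(u)}N_i(u)$.

If a section does not vanish on $W$, then its least exponent is $(0,\gamma)$, where $\gamma$ is the least exponent of its restriction to $W$. Since $\LL^r$ is very ample, $\Gamma_1(0)$ contains $0$ and the unit vectors. Therefore $\Gamma_j(0)\supseteq\Gamma_{j-n}(0)+\{0,1\}^d$. Let $\delta=rj'/(d!)^{1/d}$. Lemmas~\ref{lem:subvariety} and \ref{lem:lattice}(1) show that $N_{i+j}(u)^{1/d}\geq N_i(u)^{1/d}+\delta$ whenever $N_i(u)>0$. So in all cases
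\[
N_{i+j}(u)^{1+1/d}\geq N_i(u)^{1+1/d}+(d+1)\delta N_i(u).
\]
Summing over $i=m-j,m-2j,\dots$ and using \eqref{eq:sum}, we obtain
\[
\sum_ue^{-\tau v(u)}N_m(u)^{1+1/d}\geq(d+1)\delta\,\sigma(m,j)\,Q_m(v).
\]
Let $(s_i)$ be a basis of $R_m$ with distinct least exponents $(u_i,\gamma_i)$, and set $p_i=e^{-\tau v(s_i)}/Q_m(v)$. Lemma~\ref{lem:lattice}(2) and \eqref{eq:choice} now give
\begin{equation}\label{eq:gain}
\tau\sum p_i|\gamma_i|\geq\tau d\bigl(rj'\sigma(m,j)-\tfrac12\bigr)>d.
\end{equation}

Let $v_\eta$ be the monomial valuation which gives $(u,\gamma)$ the weight $v(u)+\eta|\gamma|$. For small $\eta>0$, its center on $X$ is $\{y\}$, and
\[
A(v_\eta)=A(v)+\eta d,\qquad v_\eta(s_i)=v(s_i)+\eta|\gamma_i|.
\]
The function $A(v_\eta)+\log\sum e^{-\tau v_\eta(s_i)}$ equals $h(x)$ at $\eta=0$, and by \eqref{eq:gain} its derivative there is negative. So $h(y)<h(x)$ by \eqref{eq:gibbs}. This holds for a dense set of $y\in W$, and $h$ takes finitely many values. Lemma~\ref{lem:semicontinuity} then gives $h(x)<h(x)$. Hence $d=0$, as claimed.

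It remains to bring the degree down from $\theta$ to below $t$. Let $s_0\in R_1$ be nonzero at $x$. Choose a basis $(s_i)$ of $R_m$ which is adapted both to $v$ and to the filtration by the subspaces $s_0^lR_{m-l}$. Let $p$ maximize the entropy on $P(x,\mathbf s)$. Since $h(p)\geq h(x)$, equation \eqref{eq:hx} forces equality throughout \eqref{eq:gibbs}. So $p_i=e^{-\tau v(s_i)}/Q_m(v)$, and $v$ is an lc place of $(X,B+\tau\sum p_i\divi s_i)$.

Write $s_i=s_0^{l_i}s_i'$ with $l_i$ maximal. As $v(s_0)=0$, we have
\[
\sum p_il_i=\sum_{l\geq1}\frac{Q_{m-l}(v)}{Q_m(v)}\geq\sigma(m,1).
\]
So $D=\tau\sum p_i\divi s_i'$ has class $\theta'\LL$ with $\theta'\leq\theta(1-\sigma(m,1)/m)<t$. Nothing has changed near $x$. Thus $(X,B+D)$ is lc at $x$ and has an lc place with center $\{x\}$. Blowing up the corresponding stratum gives a divisorial one. Now replace each $p_i$ with a slightly smaller rational number. The resulting divisor has the form $c\divi f$ and satisfies (1) and (2).
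\end{proof}

\section{Frobenius neighborhoods along a divisor}\label{S:frobenius}

In this section, $S$ is either $X$ itself or a prime divisor on $X$, and $d=\dim S$. We denote thickenings by a tilde. A \emph{geometric closed point} is a point with values in the algebraic closure of a finite field. The letter $q$ stands for a power of the characteristic of that field.

\begin{proposition}\label{prop:surjective}
Let $t>n$. There are a dense open subset $S^\circ\subseteq S$ and an arithmetic thickening with the following property. For each geometric closed point $x$ of $\tilde S^\circ$, lying on the geometric fiber $X'$ of $\tilde X$, the map
\[
H^0(X',\LL^j)\to\LL^j\otimes\OO_{X'}/\mm_x^{[q]}
\]
is surjective for all $q\gg0$ and $j\geq tq$.
\end{proposition}

After increasing $r$, we may choose $H\in|\LL^r|$, not containing $S$, such that $U=X\setminus H$ has \'etale coordinates $y_1,\dots,y_n$. If $S$ is a divisor, we arrange that $y_n$ defines $S\cap U$. Let $\partial^{(b)}=\partial_1^{(b_1)}\cdots\partial_n^{(b_n)}$ be the Hasse derivatives in these coordinates. We regard sections of $\OO(jH)$ as functions on $U$. We first need a form of Eisenstein's theorem on the denominators of algebraic power series.

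\begin{lemma}\label{lem:eisenstein}
There are an integer $C$ and a thickening such that, on every geometric fiber, $y_i\in H^0(\OO(CH))$ and
\[
\partial^{(b)}H^0(\OO(jH))\subseteq H^0(\OO((j+C|b|)H))\quad\text{for all } b\in\NN^n,\ j\geq0.
\]
\end{lemma}
\begin{proof}
Cover a smooth thickening by finitely many affine opens, each with \'etale coordinates $\xi$ and an equation $h$ for $\tilde H$. Let $J=\partial y/\partial\xi$. Choose $c$ so that $h^cy_i$ and $h^cJ^{-1}$ are regular on each of these opens.

Now work on a fiber. A Hasse derivative of order $l$ in the $\xi$ sends $h^{-j}\OO$ into $h^{-j-l}\OO$. So the increments of the two systems of coordinates satisfy
\[
\Delta y=J\,\Delta\xi+\sum_{|b|\geq2}\psi_b\,(\Delta\xi)^b,
\]
where $\psi_b$ has entries in $h^{-c-|b|}\OO$. Substitute $\Delta\xi=h^{2c+2}u$. Then $h^{-2c-2}J^{-1}\Delta y$ equals $u$ plus terms of higher order in $u$ with regular coefficients. Inverting this series, we see that the coefficient of $(\Delta y)^b$ in any monomial in $u$ lies in $h^{-(3c+2)|b|}\OO$. The Taylor series in $u$ of an element of $h^{-j}\OO$ has coefficients in $h^{-j}\OO$. So $C=3c+2$ works.
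\end{proof}

Thus derivatives whose order is small compared with $q$ cost little. The next lemma uses them to turn a section that is close to the socle into one that lies in it. Let $\kappa$ be a field of characteristic $p$, and set
\[
O=\kappa[y_1,\dots,y_n]/(y_1^q,\dots,y_n^q),\qquad O'=\kappa[z_1,\dots,z_d]/(z_1^q,\dots,z_d^q).
\]
In $O'\otimes O$, let $w_i=y_i-z_i$, where $z_n=0$ if $d=n-1$. The operators $\partial_i^{(l)}$ with $l<q$ act on $O$, and hence act $O'$-linearly on $O'\otimes O$.

\begin{lemma}\label{lem:projector}
Let $V_0\subseteq V_1\subseteq\cdots$ be subspaces of $O$ with $y_iV_j\subseteq V_{j+C}$ and $\partial_i^{(l)}V_j\subseteq V_{j+Cl}$ for $l<q$. Let $0\leq b,M<q$, with $b=0$ if $d=n$. Suppose that $g\in O'\otimes V_j$ satisfies
\[
w_n^bg\not\equiv0\pmod{(z_1,\dots,z_d)},\qquad w_i^{M+1}w_n^bg=0\quad\text{for all }i.
\]
Let $V=V_{j+3nCM}$.
\begin{enumerate}
\item If $d=n$, then $V=O$.
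\item If $d=n-1$, then $y_n^{q-1-b}O\subseteq V+y_n^{q-b}O$.
\end{enumerate}
\end{lemma}
\begin{proof}
The monomials $w^\gamma$ with all $\gamma_i<q$ are an $O'$-basis of $O'\otimes O$, and $w_i^q=0$. Write $g\equiv\sum u_\gamma w^\gamma$ modulo $w_n^{q-b}$, where $u_\gamma\in O'$ and $\gamma_n<q-b$. Let $\gamma^*=(q-1,\dots,q-1,q-1-b)$. By hypothesis, $u_\gamma=0$ unless $\gamma_i^*-M\leq\gamma_i\leq\gamma^*_i$ for all $i$. Also, some $u_{\gamma^0}$ is a unit.

The operator $w_i^l\partial_i^{(l)}$ multiplies $w^\gamma$ by $\binom{\gamma_i}{l}$. The polynomials $\binom{\cdot}{l}$, $0\leq l\leq M$, are a $\ZZ$-basis for the integer-valued functions on any $M+1$ consecutive integers. So some integral combination $\Pi_i$ of these $M+1$ operators kills the terms of our sum with $\gamma_i\neq\gamma_i^0$ and fixes the other terms. It also preserves the ideal $(w_n^{q-b})$. Therefore
\[
G=u_{\gamma^0}^{-1}w^{\gamma^*-\gamma^0}\,\Pi_1\cdots\Pi_n\,g
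\]
lies in $O'\otimes V$ and is congruent to $w^{\gamma^*}$ modulo $w_n^{q-b}$.

The coefficient in $G$ of each monomial in $z$ lies in $V$. Since
\[
(y_i-z_i)^{q-1}=\sum_{l=0}^{q-1}z_i^ly_i^{q-1-l},
\]
both statements follow.
\end{proof}

We will use two known facts about $F$-singularities.
\begin{enumerate}
\item[(F1)] A pair which is klt at a point has strongly $F$-regular, hence $F$-pure, reduction at that point over all closed points of a dense open subset of the base of a thickening \cite{Tak}. For a smooth point and a divisor $\sum c_i\divi f_i$, this implies $\prod f_i^{\lfloor c_i(q-1)\rfloor}\notin\mm^{[q]}$ for $q\gg0$ \cite{HW}.
\item[(F2)] At a smooth point in characteristic $p$, if $\phi\notin\mm^{[q]}$, then the pair with boundary $\frac1{q-1}\divi\phi$ is $F$-pure, and hence lc \cite{HW}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:surjective}]
Take $C$ as in Lemma~\ref{lem:eisenstein}. Choose $t_1$ with $n<t_1<t$, and then an integer $N\geq3$ with
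\begin{equation}\label{eq:N}
t_1+2r(3n+2)C/N<t.
\end{equation}
If $S$ is a divisor, let $\beta$ run through $0,\frac1N,\dots,\frac{N-1}N$. If $S=X$, take only $\beta=0$.

Let $K$ be an algebraic closure of $k(S)$. The generic point of $S$ defines a point $x_K$ of $X_K$, and $(X_K,\beta S_K)$ is klt there. For each $\beta$, apply Theorem~\ref{thm:center} over $K$, with $t_1$ in place of $t$ and $\eps=1/N$. After raising the section to a power, we get
\[
f\in H^0(X_K,\OO(\mu H)),\qquad c\in\QQ_{>0},\qquad cr\mu<t_1,
\]
and a divisor $E$ with center $x_K$. The pair $(X_K,\beta S_K+c\divi f)$ is klt at $x_K$, and $E$ has log discrepancy less than $1/N$.

These finitely many data are defined over a finite extension of $k(S)$. So, for a suitable thickening, they spread out over an integral affine scheme $T$ which is \'etale over $\tilde S\cap\tilde U$. Each fiber of $\tilde X\times T\to T$ has a marked point, given by the map $T\to\tilde X$. Shrink $T$ so that (F1) holds at all its closed points. Shrink it further so that each $E$ gives a divisor centered at the marked point of every fiber, with constant discrepancy and with $\ord_Ef$ and $\ord_Ey_n$ constant. Let $\tilde S^\circ$ be the image of $T$, which is open.

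For a large $q$, set
\[
M=\lceil2q/N\rceil,\qquad b=\lfloor\beta(q-1)\rfloor,\qquad g=f^{\lfloor c(q-1)\rfloor}.
\]
If $A_X(E)$ is the log discrepancy without boundary, then
\[
\ord_E(y_n^bg)>(q-1)\Bigl(A_X(E)-\frac1N\Bigr)-\ord_E(y_nf).
\]
Take $q$ so large that $q/N>\ord_E(y_nf)$. By (F2), at the marked point of \emph{every} geometric closed fiber over $T$ we then have
\begin{equation}\label{eq:killed}
\mm^{M+1}y_n^bg\subseteq\mm^{[q]}.
\end{equation}

Now fix a geometric closed point $x$ of $\tilde S^\circ$. Let $X'$ and $T'$ be the corresponding geometric fibers of $\tilde X$ and $T$ over the base of the thickening. Lift $x$ to $x'\in T'$. Translate the $y_i$ so that they vanish at $x$, and let $z_i$ be the pullback of $y_i$ to $T'$. Then $z_1,\dots,z_d$ are coordinates at $x'$.

Near the graph of $T'\to X'$, its ideal $I$ is generated by the $w_i=y_i-z_i$. So $\OO_{T'\times X'}/I^{[q]}$ is a free $\OO_{T'}$-module. As $T'$ is reduced, \eqref{eq:killed} shows that $w_i^{M+1}y_n^bg$ is zero in this module. Reducing modulo $\mm_{x'}^{[q]}$, we find that it is zero in $O'\otimes O$, where $O'=\OO_{T'}/\mm_{x'}^{[q]}$ and $O=\OO_{X'}/\mm_x^{[q]}$. On the other hand, (F1) says that $y_n^bg$ is nonzero modulo $(z_1,\dots,z_d)$ for $q\gg0$. Note that $y_n^b=w_n^b$ in both cases.

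Let $V_j\subseteq O$ be the image of $H^0(X',\OO(jH))$, and let $j_0=\lfloor t_1q/r\rfloor$. Then $g\in O'\otimes V_{j_0}$, and Lemma~\ref{lem:projector} applies. We claim that
\begin{equation}\label{eq:all}
V_{j_0+(3n+2)CM}=O.
\end{equation}
If $S=X$, this is part (1) of that lemma.

Suppose $S$ is a divisor. Say that a subspace $V$ \emph{fills level $l$} if $y_n^lO\subseteq V+y_n^{l+1}O$. By part (2), $V_{j_0+3nCM}$ fills the level $q-1-\lfloor\beta(q-1)\rfloor$ for each $\beta$. These levels include $q-1$, consecutive ones differ by at most $M$, and the lowest one $l_0$ is at most $M$. Applying $\partial_n^{(l_0)}$, we see that $V_{j_0+(3n+1)CM}$ also fills level $0$. Multiplying by $y_n^l$ for $l\leq M$, we see that $V_{j_0+(3n+2)CM}$ fills every level. Since $y_n^q=0$, this proves \eqref{eq:all}.

By \eqref{eq:N}, the difference $tq-r(j_0+(3n+2)CM)$ tends to infinity with $q$. Every large power of $\LL$ has a section which is nonzero at $x$. Multiplying by such sections gives the surjectivity for all $j\geq tq$.
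\end{proof}

\section{$F$-ampleness and ample sequences}\label{S:F-ample}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $t'$ with $n<t'<t$. Apply Proposition~\ref{prop:surjective} with $t'$, first to $S=X$, and then to each of the finitely many prime divisors contained in the complement of the resulting open set. Let $Z_t$ be the closure of the set of points lying in none of the sets $S^\circ$. It has codimension at least $2$.

Let $x_1,\dots,x_\ell\notin Z_t$. Enlarge the thickening so that each $x_i$ extends to a section of one of the $\tilde S^\circ$, and so that the hypotheses on $\calI$, $\calM$ and $\LL^r$ hold on all fibers. Work on a geometric closed fiber, and let $j=\lceil t'q\rceil$.

By Proposition~\ref{prop:surjective} and Serre vanishing, for $q\gg0$ the sheaf $\mm_{x_i}^{[q]}\otimes\LL^{j+r}$ is $0$-regular with respect to $\LL^r$. It is therefore globally generated. Let $\calJ_i=\mm_{x_1}^{[q]}\cdots\mm_{x_i}^{[q]}$, with $\calJ_0=\OO$. Then $\calJ_i\otimes\LL^{i(j+r)}$ is globally generated, and $\calJ_i/\calJ_{i+1}$ is a module over $\OO/\mm_{x_{i+1}}^{[q]}$. Using the proposition again, we see that the global sections of $\calJ_i\otimes\LL^{\ell(j+r)}$ surject onto $\calJ_i/\calJ_{i+1}$ for $0\leq i<\ell$. Since $\calJ_\ell\subseteq\calI^{[q]}$, the sections of $\LL^{\ell(j+r)}$ surject onto $\OO/\calI^{[q]}$.

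Let $\calE$ be locally free and let $m\geq t\ell$. Then $mq-\ell(j+r)\to\infty$, so $\calE\otimes\LL^{mq-\ell(j+r)}\otimes\calM^q$ is globally generated for $q\gg0$. Hence
\begin{equation}\label{eq:onto}
H^0(\calE\otimes\LL^{mq}\otimes\calM^q)\to\calE\otimes\LL^{mq}\otimes\calM^q\otimes\OO/\calI^{[q]}
\end{equation}
is surjective. By Serre vanishing, $\calE\otimes\LL^{mq}\otimes\calM^q$ has no higher cohomology for $q\gg0$. Thus neither does $\calE\otimes\calI^{[q]}\otimes\LL^{mq}\otimes\calM^q$. The Frobenius morphism is flat, so $F^{e*}\calI=\calI^{[q]}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Fix a closed fiber as above. Since $\mm_x^{[q]}\subseteq\mm_x^q$, the sheaf $\LL^j$ with $j=\lceil tq\rceil$ separates $(q-1)$-jets at $x$ on this fiber for $q\gg0$. For large $j$, all its sections lift to the thickening. So $\LL^j$ separates $(q-1)$-jets at $x$ on $X$. Thus $\eps(\LL,x)\geq(q-1)/j$ by \cite[Section~5.1]{PAG}, and we let $q\to\infty$.

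(2) Take $Z=Z_t$ with $t=n+1/\ell$. Let $\calI$ be either $\mm_x^\ell$ with $x\notin Z$, or the ideal of a subscheme of $X\setminus Z$ of length $\ell$. In both cases $\calI$ contains a product of $\ell$ maximal ideals of points outside $Z$. Shrink the thickening so that $\OO/\calI$ is flat and $H^0(\omega\otimes\LL^m)$ commutes with base change.

We now argue as in \cite{MS}. On a closed fiber, the trace map $F^e_*(\omega\otimes\LL^{mq})\to\omega\otimes\LL^m$ is surjective. It sends $F^e_*(\calI^{[q]}\otimes\omega\otimes\LL^{mq})$ into $\calI\otimes\omega\otimes\LL^m$. So \eqref{eq:onto}, with $\calE=\omega$ and $\calM=\OO$, shows that $H^0(\omega\otimes\LL^m)$ surjects onto $\omega\otimes\LL^m\otimes\OO/\calI$. The same is then true on $X$.
\end{proof}

A sequence of coherent sheaves $\G_i$ is an \emph{ample sequence} if, for each locally free coherent $\calE$, the higher cohomology of $\calE\otimes\G_i$ vanishes for $i\gg0$. By \cite[Theorem~1.3]{Ke}, this holds if and only if, for each invertible $\calH$, the sheaf $\G_i\otimes\calH$ is $F$-ample for $i\gg0$. Sequences of the following shape arise in na\"ive noncommutative blowing up \cite{KRS}. We need no assumption on the relative position of the points.

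\begin{corollary}
There is a closed subset $Z\subset X$ of codimension at least $2$ such that, for any points $x_1,x_2,\ldots\in X\setminus Z$ and any nef invertible sheaves $\calN_i$, the sheaves
\[
\G_i=\mm_{x_1}\cdots\mm_{x_i}\otimes\LL^{(n+1)i}\otimes\calN_i
\]
form an ample sequence.
\end{corollary}
\begin{proof}
Take $Z=Z_{n+1/2}$, and let $\calH$ be invertible. By Fujita's Vanishing Theorem \cite[Theorem~1.4.35]{PAG}, there is an integer $c$ such that $\LL^c\otimes\calH\otimes\calN$ is $0$-regular, and so globally generated, for all nef $\calN$. Theorem~\ref{thm:main} shows that $\G_i\otimes\calH$ is $F$-ample once $i\geq\max(1,2c)$.
\end{proof}

We end by checking that the last statement of Theorem~\ref{thm:main} cannot be improved.

\begin{remark}\label{rem:optimal}
On $\PP^n$, the sheaf $\mm_x(n)$ is not $F$-ample for any $x$. Also, for any $n\geq2$ and $m\geq1$, there is a pair $(X,\LL)$ such that $\mm_x\otimes\LL^m$ fails to be $F$-ample at every point of a subvariety of codimension $2$.
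\end{remark}
\begin{proof}
The socle of $\OO/\mm_x^{[q]}$ is spanned by a monomial of degree $n(q-1)$. It is not in the image of the polynomials of degree at most $nq-n-1$. So $H^1(\omega_{\PP^n}\otimes\mm_x^{[q]}(nq))\neq0$ for all $q$.

If $\mm_x\otimes\LL^m$ is $F$-ample, then $\eps(\LL,x)\geq1/m$, by the proof of Corollary~\ref{cor:main}(1). Miranda constructed polarized surfaces $Y$ with a point $y$ at which the Seshadri constant is less than $1/m$ \cite[Example~5.2.1]{PAG}. Take $X=Y\times\PP^{n-2}$ with the product polarization, and the subvariety $\{y\}\times\PP^{n-2}$.
\end{proof}

We do not claim that the bound is sharp for $\ell>1$.

\begin{question}
Is $\mm_x^\ell\otimes\LL^{n+\ell}$ an $F$-ample sheaf for very general $x$ and all $\ell$? Theorem~\ref{thm:main} gives the case $\ell=1$. Letting $\ell\to\infty$, a positive answer would imply the conjecture of \cite{EKL}.
\end{question}

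\end{document}
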